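\documentclass[11pt, a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{applemma}{Lemma}[section]
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{introremark}[introtheorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bb}[1]{\mathbf{#1}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\shHH}{\mathcal{HH}}
\newcommand{\Hc}{\mathrm{H}}
\newcommand{\RG}{R\Gamma}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\reqv}{\xrightarrow{\sim}}
\DeclareMathOperator{\Sym}{Sym}
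\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}

\title{\textsc{On the Hochschild--Kostant--Rosenberg decomposition for
hypersurfaces and Frobenius split varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We determine which smooth hypersurfaces in characteristic $p$ admit a
  Hochschild--Kostant--Rosenberg decomposition. In large dimension they are
  exactly those of degree prime to $p$. We also construct smooth projective
  varieties which lift to the Witt vectors together with their Frobenius, and
  whose Hochschild--Kostant--Rosenberg spectral sequence does \emph{not}
  degenerate.
\end{abstract}

\section*{Introduction}

The aim of this paper is to decide whether the Hochschild--Kostant--Rosenberg
decomposition holds in characteristic $p$ for two classes of varieties whose de
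Rham complex is known to decompose: hypersurfaces and Frobenius split varieties.

Let $X$ be a smooth variety over an algebraically closed field $k$ of
characteristic $p>0$. Its \emph{Hochschild complex} is
$\shHH_X = L\Delta^*\Delta_*\OO_X$, where $\Delta$ is the diagonal. By
\cite{HKR}, its homology sheaves are the $\Omega^a_X$. An \emph{HKR
decomposition} of $X$ is an isomorphism
\[
    \shHH_X \simeq \bigoplus_a \Omega^a_X[a]
\]
in the derived category of $X$. If one exists, then for every vector bundle $E$
the \emph{HKR spectral sequence} with coefficients in $E$,
\[
    \Hc^b(X,\Omega^a_X\otimes E) \Longrightarrow
    \HH_{a-b}(X,E) = \Hc^{b-a}(X,\shHH_X\otimes E),
\]
degenerates. When no coefficients are mentioned we take $E=\OO_X$. For
hypersurfaces we give a complete answer.

\begin{introtheorem}[Thm.~\ref{thm:hypersurfaces}]
    \label{intro:hyp}
    Let $X\subset\bb{P}^{n+1}$ be a smooth hypersurface of degree $d$ and
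    dimension $n\geq 1$, and let $q$ be the largest power of $p$ dividing $d$.
    Then $X$ admits an HKR decomposition if and only if
    \[
        q=1, \qquad\text{or}\qquad n\leq 2q-2, \qquad\text{or}\qquad
        (p,d,n)=(2,2,4).
    \]
    In these cases it can be chosen to be an equivalence of animated
    $\OO_X$-algebras.
\end{introtheorem}

The exceptional case is the Grassmannian of planes in $k^4$. In characteristic
$2$, no other smooth quadric of dimension at least $3$ has an HKR decomposition,
so the decomposition fails already for homogeneous spaces. The spectral sequence
with trivial coefficients degenerates for every smooth hypersurface \cite{AV}.
Hence the theorem also shows that degeneration is strictly weaker than
decomposition. Theorem~\ref{thm:ci} gives a version for complete intersections.

The failure is visible in Hochschild cohomology.

\begin{introcorollary}[Cor.~\ref{cor:cohomology}]
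    Let $d$ be divisible by $p$ and not a power of $p$, and let $X$ be a smooth
    hypersurface of degree $d$ and dimension $n=2d-2$. Then
    \[
        \dim \HH^{n-1}(X) < \sum_{a+b=n-1}\dim\Hc^b(X,\textstyle\bigwedge^aT_X).
    \]
\end{introcorollary}

These varieties are Fano, and the first of them are the sextic tenfolds in
characteristics $2$ and $3$.

Quadrics are Frobenius split, so Theorem~\ref{intro:hyp} rules out a
decomposition theorem for Frobenius split varieties. One could still hope for
degeneration with trivial coefficients, at least when Frobenius lifts. This is
false as well.

\begin{introtheorem}[Thm.~\ref{thm:liftable}]
    \label{intro:lift}
    For every $p$ there is a smooth projective variety $X$ over $k$ such that
    \begin{enumerate}
        \item $X$ is a finite \'etale quotient of an ordinary abelian variety,
            and $\omega_X$ is trivial;
        \item $X$ lifts to a smooth projective $W(k)$-scheme together with its
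            Frobenius, and in particular $X$ is Frobenius split;
        \item the HKR spectral sequence of $X$ does not degenerate.
    \end{enumerate}
\end{introtheorem}

\begin{introremark}
    For complete intersections of codimension at least $2$ with a degree
    divisible by $p$, Theorem~\ref{thm:ci} leaves two values of the dimension
    undecided. The varieties of Theorem~\ref{intro:lift} have large dimension,
    which we have not tried to lower.
\end{introremark}

\subsection*{Strategy of proof}

The Hochschild complex is the algebra of functions on the derived loop space of
$X$, and its homology is an exterior algebra on $\Omega^1_X$. A single map
$\Omega^1_X[1]\to\shHH_X$ inducing the identity in degree $1$ therefore
identifies $\shHH_X$ with a free animated algebra
(Prop.~\ref{prop:free}). Projective space $P$ has such a map $s$. It descends to
the hypersurface $X=V(f)$ if the class $s(\dd f)$ vanishes on $X$.

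There is a second lift $\theta_f$ of $\dd f$ to Hochschild homology, coming from
the loop space of $[\bb{A}^1/\Gm]$, and this one always vanishes on $X$. We
compare the two through their boundaries in $\HH_0(P)=k[\xi]/\xi^{n+2}$:
\[
    \delta\big(s(\dd f)\big) = d\cdot s(h), \qquad
    \delta(\theta_f) = (1+\xi)^d-1,
\]
where $h$ is the hyperplane class. If $p\nmid d$, these agree up to a unit. If
$p\mid d$, the first is zero and the second has order $q$ in $\xi$. This gives an
obstruction in $\Hc^{q-1}(X,\Omega^q_X(d))$, which we evaluate by Serre duality.

For Theorem~\ref{intro:lift} we use that the formal group of an ordinary abelian
variety is a formal torus. Its Hochschild complex is then the complex of chains
of a lattice, compatibly with automorphisms. We find an action of
$\bb{Z}^{2p-1}$ modulo $p^2$ for which this complex is not equivariantly formal,
and we realize it as a summand of an action of finite order. Twisting by an
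\'etale cover of a second abelian variety gives $X$.

\subsection*{Relation with other works}

HKR decompositions exist in characteristic $0$ \cite{Swan} and when $\dim X<p$
\cite[Thm.~4.8]{Yek}. Antieau and Vezzosi asked whether there is an HKR theorem
in characteristic $p$ \cite[Question~1.1]{AV}. They proved degeneration for
proper varieties of dimension at most $p$ and for complete intersections in
projective space. Antieau, Bhatt and Mathew \cite{ABM} found the first
non-degenerate examples by approximating classifying stacks such as $B\mu_p$.
The identity $(1+\xi)^p-1=\xi^p$, which drives our computation for hypersurfaces,
also accounts for the differential on $B\mu_p$. Mundinger \cite{Mun} showed that
there are no differentials before page $p$, and computed the one on page $p$ for
varieties which lift to $W_2(k)$.

On the de Rham side, Deligne and Illusie \cite{DI} decomposed the complex in all
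degrees when Frobenius lifts modulo $p^2$. Petrov \cite{Pet2} extended this to
quasi-Frobenius-split varieties, which answered questions of Illusie on quadrics
and flag varieties. Ishizuka and Yoshikawa \cite{IY} treat complete intersections
in toric varieties. They also find varieties with decomposable de Rham complex
and non-degenerate HKR spectral sequence. Theorem~\ref{intro:lift} shows that
this happens even in the presence of a Frobenius lift, a condition which modulo
$p^2$ is equivalent to formality of the de Rham complex as an
$\bb{E}_\infty$-algebra \cite{Pet1}. To our knowledge, neither the decomposition
for hypersurfaces nor the degeneration for Frobenius split varieties had been
decided before.

Reducing a decomposition to degree one by means of a free algebra is a familiar
device: see \cite{DI, Pet1} for de Rham complexes, \cite{AC} for derived
self-intersections, and \cite[\S3.1]{SeN} for the Hodge--Tate filtration. That
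the homology of a lattice with a group action can fail to be formal modulo $p$ goes
back at least to Totaro \cite{Tot}, and Petrov \cite{Pet1} uses the same
phenomenon for the cohomology of abelian varieties. The class in
Lemma~\ref{lem:alpha} is a dual form of Petrov's class $\alpha$, and we follow
him in detecting it over $\bb{F}_{p^2}$. What we need in addition is an action of
finite order whose obstruction survives on a free abelian group.

\subsection*{Notations and conventions}

The field $k$ is algebraically closed of characteristic $p>0$, and varieties are
separated and connected. Fibre products, and tensor products of complexes, are
derived. For a complex $K$ we write $\sh{H}_a(K)=\sh{H}^{-a}(K)$, and truncations
are homological, so that there are triangles
$\tau_{\geq a}K\to K\to\tau_{<a}K$. The free animated commutative algebra is
denoted by $\LSym$.

Let $E$ be a coherent sheaf on a smooth variety $X$. The \emph{leading term} of a
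class in $\Hc^{-i}(X,\tau_{\geq a}\shHH_X\otimes E)$ is its image in
$\Hc^{a-i}(X,\Omega^a_X\otimes E)$. The \emph{symbol} of a class in $\HH_1(X,E)$
is the section of $\sh{H}_1(\shHH_X\otimes E)=\Omega^1_X\otimes E$ that it
defines. Since
$\Hc^{-1}(X,\tau_{<2}\shHH_X\otimes E)=\Hc^0(X,\Omega^1_X\otimes E)$, a class has
symbol zero exactly when it comes from $\tau_{\geq2}\shHH_X\otimes E$.

\tableofcontents

\section{Hochschild complexes and loop spaces}

This section contains the two general tools of the paper: a criterion for the
existence of an HKR decomposition, and a Hochschild class attached to a divisor.

\subsection{Formality}

\begin{definition}
    A bounded object $K$ of a derived category is \emph{formal} if it is
    isomorphic to $\bigoplus_a\sh{H}_a(K)[a]$.
\end{definition}

\begin{lemma}[{cf.~\cite[\S1]{Del}}]
    \label{lem:formal}
    Let $K$ be a bounded complex.
    \begin{enumerate}
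        \item $K$ is formal if and only if all connecting maps
            $\tau_{<a}K\to(\tau_{\geq a}K)[1]$ vanish. In particular, retracts
            and truncations of formal complexes are formal.
        \item Suppose that for each $a$ some endomorphism $e_a$ of $K$ is the
            identity on $\sh{H}_a$ and zero on the other homology objects. Then
            $K$ is formal.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Let $a$ be the largest degree in which $K$ has homology. The condition in (1)
    is necessary and passes to retracts. If it holds, then
    $K\simeq\sh{H}_a[a]\oplus\tau_{<a}K$, and we conclude by induction.

    In (2), the endomorphism of $\tau_{<a}K$ induced by $e_a$ is zero on
    homology, hence nilpotent. So a power of $e_a$ factors through
    $\sh{H}_a[a]\to K$ and gives a retraction of this map. The hypothesis passes
    to $\tau_{<a}K$, and we use induction again.
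\end{proof}

The \emph{loop space} of a derived stack $Z$ is $LZ=Z\times_{Z\times Z}Z$. It is
functorial in $Z$ and commutes with fibre products. For a smooth variety $X$, the
map $LX\to X$ is affine with algebra $\shHH_X$. Thus $\shHH_X$ is a sheaf of
animated $\OO_X$-algebras, whose homology ring is the exterior algebra on
$\Omega^1_X$.

\begin{proposition}
    \label{prop:free}
    For a smooth variety $X$ the following are equivalent.
    \begin{enumerate}
        \item $X$ admits an HKR decomposition.
        \item There is a map $\Omega^1_X[1]\to\shHH_X$ inducing the identity on
            $\sh{H}_1$.
        \item There is an equivalence $\LSym(\Omega^1_X[1])\reqv\shHH_X$ of
            animated $\OO_X$-algebras.
    \end{enumerate}
\end{proposition}

\begin{proof}
    By d\'ecalage \cite[I.4.3.2]{Ill} we have
    $\LSym(\Omega^1_X[1])=\bigoplus_a\Omega^a_X[a]$, with the wedge product on
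    homology. Hence (3) implies (1), which implies (2). A map as in (2) extends
    to a map of algebras out of $\LSym(\Omega^1_X[1])$. On homology this is an
    endomorphism of the exterior algebra which is the identity on generators, so
    it is an isomorphism.
\end{proof}

\begin{lemma}
    \label{lem:lifting}
    Let $F$ be a vector bundle on $X$ such that
    $\Hc^a(X,F^\vee\otimes\Omega^a_X)=0$ for all $a>j$. Then every map
    $F[1]\to\Omega^j_X[j]$ lifts to $\tau_{\geq j}\shHH_X$.
\end{lemma}

\begin{proof}
    The obstruction lies in $\Hom(F,\tau_{\geq j+1}\shHH_X)$. This group is an
    iterated extension of subquotients of the groups $\Hom(F,\Omega^a_X[a])$ with
    $a>j$.
\end{proof}

\subsection{The Hochschild class of a divisor}

The loop space of $B\Gm$ is $\Gm\times B\Gm$. Let $\gamma$ be the coordinate on
the first factor. A line bundle $\sh{L}$ on a smooth variety $P$ gives a map
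$LP\to LB\Gm$, and we denote the pullback of $\gamma$ by
$\gamma(\sh{L})\in\HH_0(P)^\times$. Applying $L$ to the $d$-th power map of
$B\Gm$ shows that $\gamma(\sh{L}^{\otimes d})=\gamma(\sh{L})^d$.

Let $f$ be a non-zero section of $\sh{L}$, with divisor $D$. It has a
differential $\dd f\in\Hc^0(D,\Omega^1_P\otimes\sh{L}|_D)$. We write $\delta$ for
all the boundary maps coming from the exact sequence
\[
    0\to\OO_P\xrightarrow{\ f\ }\sh{L}\to\sh{L}|_D\to0.
\]

\begin{proposition}
    \label{prop:theta}
    There is a class $\theta_f\in\HH_1(P,\sh{L}|_D)$ with the following
    properties.
    \begin{enumerate}
        \item $\delta(\theta_f)=\gamma(\sh{L})-1$ in $\HH_0(P)$.
        \item The symbol of $\theta_f$ is $c\cdot\dd f$, for a universal constant
            $c\in k^\times$.
        \item For every smooth closed subvariety $X\subset D$, the restriction of
            $\theta_f$ to $\HH_1(X,\sh{L}|_X)$ is zero.
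    \end{enumerate}
\end{proposition}

\begin{proof}
    The pair $(\sh{L},f)$ is pulled back from the universal pair $(\sh{U},t)$ on
    $\sh{A}=[\bb{A}^1/\Gm]$, and $D=P\times_{\sh{A}}B\Gm$. The stack $L\sh{A}$ is
    the quotient by $\Gm$ of the derived zero locus of $(\gamma-1)t$ in
    $\Gm\times\bb{A}^1$. This function is not a zero divisor, so
    \[
        L\sh{A}=[\Spec R/\Gm],\qquad R=k[\gamma^{\pm1},t]/\big((\gamma-1)t\big).
    \]
    The restriction of $\sh{U}$ to $L\sh{A}\times_{\sh{A}}B\Gm$ is the complex
    $[\OO\xrightarrow{t}\sh{U}]$ on $L\sh{A}$, placed in homological degrees $1$
    and $0$. The invariant function $\gamma-1$ is a cycle of degree $1$ in it.
    We define $\theta_f$ to be the pullback of its class to $LP\times_PD$. Then
    (1) holds by construction.

    For (3), note that the map
    $LX\to LP\times_PD\to L\sh{A}\times_{\sh{A}}B\Gm$ factors through $LB\Gm$.
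    This is a classical stack, so a line bundle on it has no cohomology in degree
    $-1$.

    Statement (2) is local on $P$, so we may trivialize $\sh{L}$. By
    functoriality we may then take $P=\bb{A}^1$ and $f=t$, and we must show that
    $\theta_t$ is non-zero. Since $\bb{A}^1=\sh{A}\times_{B\Gm}\Spec k$, the loop
    space $L\bb{A}^1$ is the derived fibre of $\Spec R$ over $\gamma=1$. Its
    algebra is the Koszul complex $R\langle e\rangle$ with $\partial e=\gamma-1$,
    and $\Omega^1_{\bb{A}^1}=\sh{H}_1(R\langle e\rangle)$ is generated by $te$.
    Restricting to $t=0$ adjoins a variable $\eta$ with $\partial\eta=t$, and
    $\theta_t$ is the class of $(\gamma-1)\eta$. Now
    $\partial(e\eta)=(\gamma-1)\eta-te$, so $\theta_t$ is the image of the
    generator $te$.
\end{proof}

The constant $c$ plays no role, and from now on we absorb it into the notation
$\dd f$.

\section{Complete intersections}

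We now compare the class $\theta_f$ with the decomposition of projective space.
Throughout this section $P=\bb{P}^N$ with $N\geq2$. We use the cohomology of the
sheaves $\Omega^a_P(t)$, which is the same in all characteristics
\cite[\S1]{SGA7}. For $t>0$ they have no higher cohomology, and
$\bigoplus_{a,b}\Hc^b(P,\Omega^a_P)$ is the ring $k[h]/h^{N+1}$ on a generator
$h\in\Hc^1(P,\Omega^1_P)$. Up to a scalar, $h$ is both the hyperplane class and
the class of the Euler sequence. The facts we need about forms on complete
intersections are proved in Appendix~\ref{app}.

\subsection{Projective space}

\begin{lemma}
    \label{lem:P}
    Put $\xi=\gamma(\OO(1))-1\in\HH_0(P)$.
    \begin{enumerate}
        \item There is a map $s\colon\Omega^1_P[1]\to\shHH_P$ inducing the
            identity on $\sh{H}_1$.
        \item We have $\HH_0(P)=k[\xi]/\xi^{N+1}$, and
            $\Hc^0(P,\tau_{\geq a}\shHH_P)$ maps isomorphically onto the ideal
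            $(\xi^a)$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For $a\geq2$ we have $\Hc^a(\Omega^a_P(1))=0=\Hc^{a+1}(\Omega^a_P)$. By the
    Euler sequence $\Hc^a(T_P\otimes\Omega^a_P)=0$, and Lemma~\ref{lem:lifting}
    gives (1).

    The HKR spectral sequence of $P$ is concentrated in total degree $0$. So the
    groups $\Hc^0(P,\tau_{\geq a}\shHH_P)$ form a multiplicative filtration of
    $\HH_0(P)$ with graded ring $k[h]/h^{N+1}$. Apply
    Proposition~\ref{prop:theta} to a linear form $x$. It shows that
    $\xi=\delta(\theta_x)$ lies in the first step of the filtration and has
    leading term $\delta(\dd x)$. This is non-zero because
    $\Hc^0(P,\Omega^1_P(1))=0$, and (2) follows.
\end{proof}

We fix $s$, and we normalize $h$ to be the leading term of $\xi$. Let $f$ be a
non-zero form of degree $d>0$, with divisor $D$. For $a\geq2$ put
\[
    G^a=\Hc^{-1}\big(P,\tau_{\geq a}\shHH_P\otimes\OO_D(d)\big).
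\]
The sheaves $\Omega^j_P(d)$ have no higher cohomology, so
$\tau_{\geq a}\shHH_P(d)$ has no hypercohomology in degrees $-1$ and $0$. Hence
\begin{equation}
    \label{eq:G}
    \delta\colon G^a\reqv(\xi^a)\qquad\text{for all }a\geq2.
\end{equation}
In particular $G^a$ is a subgroup of $\HH_1(P,\OO_D(d))$. It consists of the
classes with symbol zero and boundary in $(\xi^a)$.

\begin{proposition}
    \label{prop:compare}
    Let $q$ be the largest power of $p$ dividing $d$.
    \begin{enumerate}
        \item If $q=1$, then $\theta_f=w\cdot s(\dd f)$ for a unit
            $w\in\HH_0(P)$.
        \item If $q>1$, then $\delta(\dd f)=0$, and $\dd f\wedge h^b=0$ in
            $\Hc^b(D,\Omega^{b+1}_P(d)|_D)$ for all $b\geq1$.
        \item If $q>1$, then $\varepsilon_f=\theta_f-s(\dd f)$ lies in $G^q$ and
            $\xi\theta_f$ lies in $G^{q+1}$. Their leading terms have boundaries
            $(d/q)h^q$ and $(d/q)h^{q+1}$ respectively.
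    \end{enumerate}
\end{proposition}

\begin{proof}
    We have $\delta(\theta_f)=(1+\xi)^d-1$. Taking leading terms gives
    $\delta(\dd f)=d\cdot h$, and hence $\delta(s(\dd f))=d\cdot s(h)$. Note that
    $s(h)\equiv\xi$ modulo $\xi^2$.

    If $q=1$, there is therefore a $w\in1+(\xi)$ with
    $\delta(\theta_f)=w\cdot\delta(s(\dd f))$. The class
    $\theta_f-w\cdot s(\dd f)$ has symbol zero and boundary zero, so it vanishes
    by \eqref{eq:G}.

    Suppose that $q>1$. Then $\delta(\dd f)=0$, and (2) follows because $\delta$
    is injective on $\Hc^b(D,\Omega^{b+1}_P(d)|_D)$ for $b\geq1$. The classes
    $\varepsilon_f$ and $\xi\theta_f$ have symbol zero. Their boundaries are
    \[
        (1+\xi^q)^{d/q}-1\equiv(d/q)\,\xi^q \pmod{\xi^{q+1}}
    \]
    and $\xi$ times this element. Now apply \eqref{eq:G}.
\end{proof}

\subsection{The obstruction}

Let $X=V(f_1,\dots,f_c)\subset P$ be a smooth complete intersection of dimension
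$n=N-c\geq1$, and let $d_i=\deg f_i$. Restricting $s$ to $X$ gives a map
\[
    u\colon\Omega^1_P|_X[1]\to\shHH_P|_X\to\shHH_X,
\]
which induces the projection $\Omega^1_P|_X\to\Omega^1_X$ on $\sh{H}_1$. Consider
the conormal sequence
\begin{equation}
    \label{eq:conormal}
    0\to\bigoplus_i\OO_X(-d_i)\xrightarrow{(\dd f_i)}\Omega^1_P|_X
    \to\Omega^1_X\to0.
\end{equation}
The composite $u\circ\dd f_i$ is an element of $\HH_1(X,\OO_X(d_i))$, namely the
restriction of $s(\dd f_i)$. By Propositions~\ref{prop:theta}(3) and
\ref{prop:compare},
\begin{equation}
    \label{eq:obstruction}
    u\circ\dd f_i=
    \begin{cases}
        0 & \text{if } p\nmid d_i,\\
        -\varepsilon_{f_i}|_X & \text{if } p\mid d_i.
    \end{cases}
\end{equation}

\begin{theorem}
    \label{thm:ci}
    Let $q_i$ be the largest power of $p$ dividing $d_i$.
    \begin{enumerate}
        \item Suppose that for every $i$ we have $q_i=1$ or $n\leq2q_i-2$. Then
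            $X$ admits an HKR decomposition.
        \item Suppose that $q_i>1$ and $n\geq2q_i+1$ for some $i$. Then the HKR
            spectral sequence with coefficients in $\OO_X(d_i)$ has a non-zero
            differential with target in total degree $1$. In particular $X$ has
            no HKR decomposition.
    \end{enumerate}
\end{theorem}

\begin{proof}
    (1) If $q_i>1$, the class $\varepsilon_{f_i}|_X$ comes from
    $\Hc^{-1}(X,\tau_{\geq q_i}\shHH_X(d_i))$. This group is built from the
    groups $\Hc^{a-1}(X,\Omega^a_X(d_i))$ with $a\geq q_i$. They vanish by
    Lemma~\ref{lem:X}(1), since $2a-1>n$. Thus $u\circ\dd f_i=0$ for all $i$. By
    \eqref{eq:conormal}, $u$ factors through $\Omega^1_X[1]$, and
    Proposition~\ref{prop:free} applies.

    (2) Write $f,d,q$ for $f_i,d_i,q_i$, and let $D=V(f)$. Restricting
    $\xi\theta_f\in G^{q+1}$ to $X$ gives a class
    \[
        y\in\Hc^{-1}\big(X,\tau_{\geq q+1}\shHH_X(d)\big),
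    \]
    whose image in $\HH_1(X,\OO_X(d))$ is zero by
    Proposition~\ref{prop:theta}(3). By Proposition~\ref{prop:compare}(3), the
    leading term of $y$ is the image of a non-zero class under
    \[
        \Hc^q\big(D,\Omega^{q+1}_P(d)|_D\big)\to
        \Hc^q\big(X,\Omega^{q+1}_P(d)|_X\big)\to
        \Hc^q\big(X,\Omega^{q+1}_X(d)\big).
    \]
    The first map is injective by Lemma~\ref{lem:tor}, because $f$ is a minimal
    generator of the ideal of $X$. By Lemma~\ref{lem:X}(3), the kernel of the
    second is spanned by the classes $\dd f_j\wedge h^q$ with $d_j=d$, and these
    vanish by Proposition~\ref{prop:compare}(2). So the leading term of $y$ is a
    non-zero permanent cycle which represents zero in the abutment. It must be
    hit by a differential.
\end{proof}

\begin{corollary}
    \label{cor:cohomology}
    Let $d$ be divisible by $p$ and not a power of $p$, and let $X$ be a smooth
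    hypersurface of degree $d$ and dimension $n=2d-2$. Then
    $\dim\HH^{n-1}(X)<\sum_{a+b=n-1}\dim\Hc^b(X,\bigwedge^aT_X)$.
\end{corollary}

\begin{proof}
    We have $\omega_X^{-1}=\OO_X(d)$ and
    $\bigwedge^aT_X=\Omega^{n-a}_X\otimes\omega_X^{-1}$. Duality for the diagonal
    gives $\HH^{n-1}(X)=\HH_1(X,\omega_X^{-1})$. If $q$ is the largest power of
    $p$ dividing $d$, then $d\geq2q$, so $n\geq4q-2\geq2q+1$. Now apply
    Theorem~\ref{thm:ci}(2).
\end{proof}

\subsection{Hypersurfaces}

Let $X=V(f)$ be a smooth hypersurface of degree $d$ and dimension $n$. Until
Theorem~\ref{thm:hypersurfaces} we assume that $q>1$ and $n\geq2q-1$, and we put
$m=n-q$. Let $\bar\varepsilon\in\Hc^{q-1}(X,\Omega^q_P(d)|_X)$ be the leading term
of $\varepsilon_f$, and let
\[
    \bar\varepsilon_X\in\Hc^{q-1}\big(X,\Omega^q_X(d)\big)
    =\Ext^{q-1}\big(\OO_X(-d),\Omega^q_X\big)
\]
be its image. We will use the exact sequences
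\begin{equation}
    \label{eq:wedge}
    0\to\Omega^a_X(t)\xrightarrow{\ \dd f\wedge\ }\Omega^{a+1}_P(t+d)|_X
    \to\Omega^{a+1}_X(t+d)\to0.
\end{equation}
For $t>0$ the middle term has no higher cohomology, since it is the cokernel of
an injection $\Omega^{a+1}_P(t)\to\Omega^{a+1}_P(t+d)$.

\begin{lemma}
    \label{lem:duality}
    There is a class $v\in\Ext^{q-1}(\Omega^1_P|_X,\Omega^q_X)$ with
    $v\circ\dd f=\bar\varepsilon_X$ if and only if
    \[
        (m+1)\,h\otimes h^m\neq0\qquad\text{in }
        \Hc^{m+1}\big(X,\Omega^1_P|_X\otimes\Omega^m_X\big).
    \]
\end{lemma}

\begin{proof}
    By Serre duality, $v$ exists if and only if $\bar\varepsilon_X\wedge z=0$ for
    all $z\in\Hc^{m+1}(X,\Omega^m_X(-d))$ such that $\dd f\otimes z=0$ in
    $\Hc^{m+1}(X,\Omega^1_P|_X\otimes\Omega^m_X)$. We compute both expressions for
    an arbitrary $z$.

    Since $0<m+1<n$, Lemma~\ref{lem:tor} shows that
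    $\Hc^{m+1}(X,\Omega^{m+1}_P|_X)$ is the line spanned by $h^{m+1}$. Write
    \[
        \dd f\wedge z=\lambda(z)\,h^{m+1}.
    \]
    As $2(m+1)>n$, the class $h^{m+1}$ vanishes in $\Hc^{m+1}(X,\Omega^{m+1}_X)$
    by Lemma~\ref{lem:X}(2). So \eqref{eq:wedge} shows that the linear form
    $\lambda$ is not zero.

    The isomorphism $\Omega^n_X\cong\Omega^{n+1}_P(d)|_X$ takes
    $\bar\varepsilon_X\wedge z$ to $\pm\lambda(z)\,\bar\varepsilon\wedge h^{m+1}$.
    The boundary of this class is $\pm\lambda(z)(d/q)h^{n+1}$. Hence
    $\bar\varepsilon_X\wedge z=0$ if and only if $\lambda(z)=0$.

    Next, let $\kappa\colon\Omega^{m+1}_P|_X\to\Omega^1_P|_X\otimes\Omega^m_X$ be
    given by
    \[
        \kappa(\omega_0\wedge\dots\wedge\omega_m)=\sum_i(-1)^i\,\omega_i\otimes
        \omega_0\wedge\dots\wedge\widehat{\omega_i}\wedge\dots\wedge\omega_m .
    \]
    Since $\dd f$ vanishes in $\Omega^1_X(d)$, we have
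    $\kappa(\dd f\wedge z)=\dd f\otimes z$. By graded commutativity of the cup
    product, each of the $m+1$ terms of $\kappa(h^{m+1})$ equals $h\otimes h^m$.
    Thus $\dd f\otimes z=\lambda(z)(m+1)\,h\otimes h^m$, and the lemma follows.
\end{proof}

\begin{lemma}
    \label{lem:vanishing}
    The class $(m+1)\,h\otimes h^m$ is non-zero if and only if
    $(p,d,n)=(2,2,4)$.
\end{lemma}

\begin{proof}
    If $n>2q$, then $2m>n$, and $h^m$ vanishes in $\Hc^m(X,\Omega^m_X)$ by
    Lemma~\ref{lem:X}(2). If $n=2q-1$, then $m+1=q$ is zero in $k$.

    There remains the case $n=2q$. Then $m=q$, and $m+1$ is invertible. By the
    Euler sequence, $h\otimes h^q$ vanishes if and only if $h^q$ is in the image
    of the multiplication map
    \begin{equation}
        \label{eq:mult}
        \Hc^0(P,\OO(1))\otimes\Hc^q\big(X,\Omega^q_X(-1)\big)\to\Hc^q(X,\Omega^q_X).
    \end{equation}

    Suppose that $d>2$. Composing $q$ boundary maps of the sequences
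    \eqref{eq:wedge} gives maps
    \[
        \partial\colon\Hc^0\big(X,\Omega^n_X(qd+t)\big)\to\Hc^q\big(X,\Omega^q_X(t)\big),
    \]
    which commute with multiplication by linear forms. For $t=0$, the image of
    $\partial$ contains $h^q$. Indeed, $h^q$ lifts along the last boundary map by
    Proposition~\ref{prop:compare}(2), and the others are surjective because the
    middle terms have no higher cohomology. Now
    $\Omega^n_X(qd)=\OO_X((q+1)(d-2))$ is a positive twist, so each of its
    sections is a sum of multiples of linear forms. Hence $h^q$ is in the image
    of \eqref{eq:mult}.

    Suppose that $d=2$. Then $p=q=2$ and $n=4$, and we may take
    $f=x_0x_1+x_2x_3+x_4x_5$. The class $h^2$ is non-zero, as it is non-zero on a
    plane in $X$. So it suffices to show that $\Hc^2(X,\Omega^2_X(-1))=0$. The
    dual of this group is $\Hc^2(X,\Omega^2_X(1))$, which by \eqref{eq:wedge} is
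    a quotient of $\Hc^1(X,\Omega^3_X(3))=\Hc^1(X,T_X(-1))$. By the normal and
    Euler sequences, the latter is the quotient of $\Hc^0(X,\OO(1))$ by the
    partial derivatives of $f$, which is zero.
\end{proof}

\begin{theorem}
    \label{thm:hypersurfaces}
    A smooth hypersurface $X$ of degree $d$ and dimension $n\geq1$ admits an HKR
    decomposition if and only if $q=1$, or $n\leq2q-2$, or $(p,d,n)=(2,2,4)$. In
    these cases $\shHH_X\simeq\LSym(\Omega^1_X[1])$ as animated $\OO_X$-algebras.
\end{theorem}

\begin{proof}
    The last statement follows from Proposition~\ref{prop:free}. By
    Theorem~\ref{thm:ci}(1) we may assume that $q>1$ and $n\geq2q-1$.

    Suppose that $X$ has an HKR decomposition. Then there is a map
    $\rho\colon\shHH_X\to\Omega^q_X[q]$ inducing the identity on $\sh{H}_q$. Its
    restriction to $\tau_{\geq q}\shHH_X$ is the canonical projection, so
    \eqref{eq:obstruction} gives $(\rho\circ u)\circ\dd f=-\bar\varepsilon_X$. By
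    Lemmas~\ref{lem:duality} and \ref{lem:vanishing}, $(p,d,n)=(2,2,4)$.

    Conversely, in this case the same lemmas give a map
    $v\colon\Omega^1_P|_X[1]\to\Omega^2_X[2]$ with
    $v\circ\dd f=\bar\varepsilon_X$. For $a=3,4$ we have
    $\Hc^a(X,\Omega^a_X(1))=0$ by Lemma~\ref{lem:X}(1). We also have
    $\Hc^{a+1}(X,\Omega^a_X)=0$, since $\Hc^4(X,\Omega^3_X)$ is dual to
    $\Hc^0(X,\Omega^1_X)$ and $X$ is rational. By the Euler sequence,
    $\Hc^a(X,T_P|_X\otimes\Omega^a_X)=0$ for $a>2$. So Lemma~\ref{lem:lifting}
    lifts $v$ to a map $\tilde v$ into $\tau_{\geq2}\shHH_X$.

    The class $\tilde v\circ\dd f-\varepsilon_f|_X$ has leading term zero, so it
    comes from $\Hc^{-1}(X,\tau_{\geq3}\shHH_X(2))$. This group vanishes by
    Lemma~\ref{lem:X}(1). Hence $(u+\tilde v)\circ\dd f=0$, and $u+\tilde v$
    factors through a map $\Omega^1_X[1]\to\shHH_X$ which is the identity on
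    $\sh{H}_1$.
\end{proof}

\section{Varieties with a Frobenius lift}

We turn to Theorem~\ref{intro:lift}. The proof has three steps:
\begin{itemize}
    \item finding an obstruction to the equivariant formality of the chains of a
        lattice which only depends on the lattice modulo $p^2$
        (Lemma~\ref{lem:lambda});
    \item showing that it is non-zero for an action of $\bb{Z}^{2p-1}$ through a
        finite $p$-group (Proposition~\ref{prop:lattice});
    \item embedding the resulting spectral sequence in an HKR spectral sequence
        (Theorem~\ref{thm:liftable}).
\end{itemize}

\subsection{Chains of a lattice}

Let $\Lambda$ be a free module of finite rank over $\bb{Z}$, or over
$\bb{Z}/p^e$ with $e\geq2$. Put $V=\Lambda\otimes_{\bb{Z}}k$ (the ordinary tensor
product), and let $I\subset k[\Lambda]$ be the augmentation ideal, so that
$I/I^2=V$. We denote by $C(\Lambda)$ the normalized bar complex of $k[\Lambda]$.
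It has $I^{\otimes j}$ in degree $j$, it is functorial in $\Lambda$, and it
computes $k\otimes_{k[\Lambda]}k$. If $\Lambda$ is free over $\bb{Z}$, its
homology is $\bigwedge^\bullet V$.

Filter $C(\Lambda)$ by letting $F^w$ be the sum of the
$I^{a_1}\otimes\dots\otimes I^{a_j}$ with $\sum a_i\geq w$, and put
\[
    \overline C(\Lambda)=C(\Lambda)/F^{p+1}.
\]
For $w\leq p$, the quotient $F^w/F^{w+1}$ is the part $B_w(V)$ of weight $w$ in
the bar complex of $\Sym V$. Its only homology is $\bigwedge^wV$, in degree $w$.
We write $S^w$ for $\Sym^w$, and
\[
    \iota\colon S^pV[1]\to B_p(V)
\]
for the inclusion of the term of degree $1$.

\begin{lemma}
    \label{lem:truncation}
    The complex $\overline C(\Lambda)$ depends only on $\Lambda/p^2$, and does so
    functorially. If $\Lambda$ is free over $\bb{Z}$, then
    $\tau_{<p+1}C(\Lambda)\reqv\overline C(\Lambda)$.
\end{lemma}

\begin{proof}
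    The complex depends only on the augmented algebra $k[\Lambda]/I^{p+1}$, and
    $[p^2x]-1=([x]-1)^{p^2}$ lies in $I^{p+1}$ for $x\in\Lambda$. This proves the
    first claim. The spectral sequence of the filtration of $\overline C(\Lambda)$
    has no differentials, as they would raise the weight and lower the degree. So
    $\sh{H}_w(\overline C(\Lambda))=\bigwedge^wV$ for $w\leq p$. The shuffle
    product of cycles $[x_1]-1,\dots,[x_w]-1$ lies in $F^w$ and has class
    $x_1\wedge\dots\wedge x_w$ in both complexes. The second claim follows.
\end{proof}

The truncated logarithm
$x\mapsto\sum_{0<i<p}(-1)^{i-1}([x]-1)^i/i$ is a homomorphism $\Lambda\to I/I^p$.
It defines a functorial linear section $V\to I/I^p$ of the projection to $V$. Let
$\widetilde V\subset I/I^{p+1}$ be the preimage of this copy of $V$. If a group
$\pi$ acts on $\Lambda$, we obtain an extension of $k[\pi]$-modules
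\[
    0\to S^pV\to\widetilde V\to V\to0,
\]
whose class we denote by $\lambda_\Lambda\in\Ext^1_\pi(V,S^pV)$.

\begin{lemma}
    \label{lem:lambda}
    If $\overline C(\Lambda)$ is formal as a complex of $k[\pi]$-modules, then
    $\iota\circ\lambda_\Lambda=0$.
\end{lemma}

\begin{proof}
    The term of degree $1$ of $\overline C(\Lambda)$ is $I/I^{p+1}$, and it
    consists of cycles. So the extension above, placed in degree $1$, maps to the
    exact sequence of complexes
    \[
        0\to B_p(V)\to\overline C(\Lambda)\to C(\Lambda)/F^p\to0 .
    \]
    Hence $\iota\circ\lambda_\Lambda$ factors through the connecting map of this
    sequence, up to a shift. The sequence is the truncation triangle of
    $\overline C(\Lambda)$ at $p$, so its connecting map vanishes by
    Lemma~\ref{lem:formal}(1).
\end{proof}

\subsection{An action which is not formal}

Choose a quadratic order $\mathfrak{o}$ with $\mathfrak{o}/p\cong\bb{F}_{p^2}$,
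and a ring map $\mathfrak{o}\to k$, written $b\mapsto\bar b$. Put
\[
    \pi_0=\mathfrak{o}^{p-1},\qquad
    \pi=\pi_0\times\bb{Z}\cong\bb{Z}^{2p-1},\qquad G=\pi/p^4\pi .
\]
Let $\Lambda$ be the free $\mathfrak{o}/p^4$-module with basis
$e_0,\dots,e_{p-1}$. We let $(b_1,\dots,b_{p-1})\in\pi_0$ act
$\mathfrak{o}$-linearly by
\[
    e_0\mapsto e_0+\sum_{i\geq1}b_ie_i,\qquad e_i\mapsto e_i\quad(i\geq1),
\]
and we let the generator $\sigma$ of $\bb{Z}$ act by the scalar $1+p$. This
action of $\pi$ factors through $G$. Let $\varphi\colon V\to S^pV$ be the
$k$-linear map with $\varphi(x)=x^p$ for $x\in\Lambda$. It is equivariant.

\begin{lemma}
    \label{lem:alpha}
    The map $\iota\circ\varphi\colon V[1]\to B_p(V)$ is non-zero in the derived
    category of $k[\pi_0]$-modules.
\end{lemma}

\begin{proof}
    Define $x_i,x_i'\in\Hom(\pi_0,k)$ by $x_i(b)=\bar b_i$ and
    $x_i'(b)=\bar b_i^{\,p}$. They form a basis, and $\Hc^*(\pi_0,k)$ is the
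    exterior algebra on them. The two embeddings of $\bb{F}_{p^2}$ in $k$ give a
    decomposition $V=U\oplus U'$. Here $U$ has a basis $e_0,\dots,e_{p-1}$, and is
    an extension of trivial modules
    \[
        0\to W\to U\xrightarrow{\ e_0^*\ }k\to0
    \]
    with class $x=\sum_{i\geq1}x_ie_i\in\Hc^1(\pi_0,W)$. The module $U'$, with
    basis $e_i'$, is described in the same way by the $x_i'$. The component
    $\psi\colon U'\to S^pU$ of $\varphi$ sends $e_i'$ to $e_i^p$. Since $\iota$ is
    functorial in the vector space, it suffices to show that
    $\iota\circ\psi\colon U'[1]\to B_p(U)$ is non-zero.

    Antisymmetrization embeds $\bigwedge^{j-1}U\otimes S^{p-j+1}U$ in the term of
    degree $j$ of $B_p(U)$, for $1\leq j\leq p$. These form a subcomplex on which
    the bar differential is the Koszul differential up to sign. The inclusion is
    a quasi-isomorphism, as both complexes have one-dimensional homology, located
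    in their top degree. Thus $\iota$ is, up to sign, the class in
    $\Ext^{p-1}_{\pi_0}(S^pU,\bigwedge^pU)$ of the Koszul sequence
    \[
        0\to\textstyle\bigwedge^pU\to\bigwedge^{p-1}U\otimes U\to\dots\to
        U\otimes S^{p-1}U\to S^pU\to0 .
    \]
    Contraction with $e_0^*$ gives equivariant maps
    $\bigwedge^jU\to\bigwedge^{j-1}W$. Up to signs, they define a morphism from
    this sequence to the exact sequence
    \[
        0\to\textstyle\bigwedge^{p-1}W\to\bigwedge^{p-2}W\otimes U\to\dots\to
        S^{p-1}U\to k\to0 .
    \]
    It is an isomorphism on the left, and on the right it is the coefficient
    $\mu\colon S^pU\to k$ of $e_0^p$. The second sequence is the $(p-1)$-st
    symmetric power of the resolution $[W\to U]$ of $k$. It receives a map from
    the $(p-1)$-st tensor power, so its class is, up to sign, the image of
    $x^{\cup(p-1)}$ in $\Hc^{p-1}(\pi_0,\bigwedge^{p-1}W)$. This image is
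    $\pm(p-1)!\,x_1\cdots x_{p-1}$.

    The map $\mu\circ\psi$ is the projection $U'\to k$. Hence $\iota\circ\psi$
    is, up to a unit, the image of $x_1\cdots x_{p-1}$ under
    \[
        \Hc^{p-1}(\pi_0,k)\to\Ext^{p-1}_{\pi_0}(U',k).
    \]
    By the long exact sequence for $U'$, the kernel of this map lies in the ideal
    generated by $x_1',\dots,x_{p-1}'$. That ideal does not contain
    $x_1\cdots x_{p-1}$.
\end{proof}

\begin{proposition}
    \label{prop:lattice}
    There is a $G$-module $M$, free of finite rank over $\bb{Z}$, such that
    $C(M)$ is not formal as a complex of $k[\pi]$-modules.
\end{proposition}

\begin{proof}
    We first show that $\overline C(\Lambda)$ is not formal. The element $\sigma$
    acts trivially on $V$, and for $x\in\Lambda$ we have
    \[
        \sigma([x]-1)=[x]^{1+p}-1\equiv([x]-1)+([x]-1)^p\pmod{I^{p+1}}.
    \]
    So $\sigma-1$ acts on $\widetilde V$ as the composite
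    $\widetilde V\to V\xrightarrow{\varphi}S^pV$. In the K\"unneth decomposition
    \[
        \Ext^1_\pi(V,S^pV)=\Ext^1_{\pi_0}(V,S^pV)\ \oplus\
        \Hom_{\pi_0}(V,S^pV)\otimes\Hc^1(\bb{Z},k),
    \]
    the second component of $\lambda_\Lambda$ is therefore $\pm\varphi$. As
    $\sigma$ also acts trivially on $B_p(V)$, the corresponding component of
    $\iota\circ\lambda_\Lambda$ is $\pm\iota\circ\varphi$. By
    Lemmas~\ref{lem:alpha} and \ref{lem:lambda}, $\overline C(\Lambda)$ is not
    formal.

    Now choose a surjection $\beta\colon Q\to\Lambda$ from a free
    $\bb{Z}[G]$-module of finite rank, and put $M=\beta^{-1}(p^2\Lambda)$. There
    are equivariant maps
    \[
        \Lambda/p^2\Lambda=Q/M\xrightarrow{\ p^2\ }M/p^2M
        \xrightarrow{\ \beta\ }p^2\Lambda .
    \]
    Their composite is multiplication by $p^2$, which is an isomorphism because
    $\Lambda$ is free over $\bb{Z}/p^4$. So $\Lambda/p^2$ is a retract of
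    $M/p^2$. By Lemma~\ref{lem:truncation}, $\overline C(\Lambda)$ is a retract of
    $\tau_{<p+1}C(M)$, and we conclude by Lemma~\ref{lem:formal}(1).
\end{proof}

\begin{corollary}
    \label{cor:ss}
    Let $M'=M\oplus M$. The spectral sequence
    \[
        \Hc^b\big(\pi,\sh{H}_a(C(M'))\big)\Longrightarrow\Hc^{b-a}\big(\pi,C(M')\big)
    \]
    does not degenerate.
\end{corollary}

\begin{proof}
    Write $C=C(M)$, and let $\ell$ be the rank of $M$. The shuffle map is an
    equivariant quasi-isomorphism $C\otimes C\to C(M')$. The top homology of $C$
    is a character of the $p$-group $G$, hence trivial. So the diagonal of $M$
    gives a map $k[\ell]\to C\to C\otimes C$. On homology this is the
    comultiplication of the top exterior power, which is a perfect copairing.
    Hence $C\simeq C^\vee[\ell]$ and $C(M')\simeq R\Hom_k(C,C)[\ell]$.

    Suppose that the spectral sequence degenerates. Then its edge map is
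    surjective, so every equivariant endomorphism of degree $0$ of
    $\bigoplus_a\sh{H}_a(C)$ comes from an endomorphism of $C$ in the derived
    category of $k[\pi]$-modules. By Lemma~\ref{lem:formal}(2), this contradicts
    Proposition~\ref{prop:lattice}.
\end{proof}

\subsection{Construction of the variety}

Let $E$ be an ordinary elliptic curve over $k$, and let $Y=E^{2p-1}$. The maximal
pro-$p$ quotient of $\pi_1(Y)$ is $\bb{Z}_p^{2p-1}$, and we identify it with the
pro-$p$ completion $\widehat\pi$ of $\pi$. This defines an isogeny $Y'\to Y$ which
is an \'etale $G$-torsor. For a complex $K$ of $k[G]$-modules, we write $K_Y$ for
the complex on $Y$ obtained from $\OO_{Y'}\otimes_kK$ by descent. The functor
$K\mapsto K_Y$ is exact.

\begin{lemma}
    \label{lem:comparison}
    If the total homology of $K$ is finite-dimensional, there is a natural
    isomorphism $\RG(\pi,K)\simeq\RG(Y,K_Y)$.
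\end{lemma}

\begin{proof}
    View $K$ as a complex of \'etale local systems on $Y$. There are natural maps
    \[
        \RG(\pi,K)\leftarrow\RG_{\mathrm{cont}}(\widehat\pi,K)\to
        \RG(Y_{\text{\'et}},K)\to\RG(Y,K_Y).
    \]
    We claim that the first, and the composite of the other two, are
    isomorphisms. Every finite-dimensional $k[G]$-module is a successive
    extension of trivial ones, so we may take $K=k$. The cohomology rings of
    $\pi$, of $\widehat\pi$ and of $\OO_Y$ are exterior algebras on their parts of
    degree $1$. In degree $1$ the first map is bijective, and so is
    $\Hc^1(Y_{\text{\'et}},\bb{F}_p)\otimes k\to\Hc^1(Y,\OO_Y)$, because $Y$ is
    ordinary.
\end{proof}

The group $G$ acts on the abelian variety $A=\Hom(M',E)$ by group automorphisms.
Its diagonal action on $Y'\times A$ is free.

\begin{theorem}
    \label{thm:liftable}
    The smooth projective variety $X=(Y'\times A)/G$ has trivial canonical bundle
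    and lifts to a smooth projective $W(k)$-scheme together with its Frobenius.
    Its HKR spectral sequence does not degenerate.
\end{theorem}

\begin{proof}
    The $p$-group $G$ acts trivially on the line $\Hc^0(Y'\times A,\omega)$, so
    $\omega_X$ is trivial.

    Let $\sh{E}$ be the Serre--Tate canonical lift of $E$ to $W(k)$. It carries a
    semilinear lift of Frobenius which respects the group law
    \cite[Appendix]{MS}. Hence $\Hom(M',\sh{E})$ is a lift of $A$ with a
    $G$-equivariant Frobenius lift. Finite \'etale covers of $\sh{E}^{2p-1}$ are
    equivalent to those of $Y$. So the torsor $Y'$ lifts to a torsor $\sh{Y}'$
    over $\sh{E}^{2p-1}$, and its Frobenius lifts $G$-equivariantly. The quotient
    of $\sh{Y}'\times\Hom(M',\sh{E})$ by $G$ is the required lift of $X$.

    Since $E$ is ordinary, its formal group is $\widehat{\bb{G}}_m$. The
    completed local ring of $A$ at $0$ is therefore the completion of $k[M']$,
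    equivariantly for $G$. It follows that $k\otimes_{\OO_A}k\simeq C(M')$. The
    automorphism $(a,b)\mapsto(a,b-a)$ of $A\times A$ is equivariant and takes
    the diagonal to $A\times0$. This gives a $G$-equivariant equivalence
    \[
        \shHH_A\simeq\OO_A\otimes_kC(M').
    \]
    We have $\shHH_{Y'\times A}=\shHH_{Y'}\boxtimes\shHH_A$, and the unit and
    augmentation make $\OO_{Y'}$ an equivariant retract of $\shHH_{Y'}$. So
    $\OO_{Y'\times A}\otimes_kC(M')$ is an equivariant retract of
    $\shHH_{Y'\times A}$. Hochschild complexes commute with \'etale pullback.
    Writing $g\colon X\to Y$ for the projection, we conclude by descent that
    $g^*C(M')_Y$ is a retract of $\shHH_X$.

    The fixed point $0\in A$ gives a section of $g$. Hence the hypercohomology
    spectral sequence of $C(M')_Y$ on $Y$ is a retract of that of $g^*C(M')_Y$ on
    $X$, and so of the HKR spectral sequence of $X$. By
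    Lemma~\ref{lem:comparison}, applied to the truncations of $C(M')$, it is the
    spectral sequence of Corollary~\ref{cor:ss}, which does not degenerate.
\end{proof}

A lift of Frobenius modulo $p^2$ splits the Cartier operator on top forms
\cite{BTLM}, so $X$ is Frobenius split. This completes the proof of
Theorem~\ref{intro:lift}.

\appendix

\section{Differential forms on complete intersections}
\label{app}

The computations below are standard (cf.~\cite{SGA7}). We prove them because we
need them when $p$ divides the degrees. Let $S=k[x_0,\dots,x_N]$, with irrelevant
ideal $\mathfrak{m}$, and let $P=\bb{P}^N$.

\begin{applemma}
    \label{lem:tor}
    Let $Z\subset P$ be a complete intersection of dimension $n\geq1$, possibly
    singular, with homogeneous ideal $J$. For $0<b<n$ there are isomorphisms
    \[
        \Hc^b\big(Z,\Omega^a_P(t)|_Z\big)\cong\Tor^S_{a-b}(S/J,k)_t ,
    \]
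    compatible with restriction to smaller complete intersections. In particular,
    for $0<b<n$:
    \begin{enumerate}
        \item the group vanishes if $b>a$ or $t<0$;
        \item for $a=b$ it vanishes if $t\neq0$, and has basis $h^a$ if $t=0$;
        \item for $a=b+1$ it is $(J/\mathfrak{m}J)_t$.
    \end{enumerate}
    The vanishing for $t<0$ also holds when $b=0$.
\end{applemma}

\begin{proof}
    The Koszul resolution
    \[
        0\to\Omega^a_P\to\textstyle\bigwedge^aS_1\otimes\OO(-a)\to\dots\to
        S_1\otimes\OO(-1)\to\OO\to0
    \]
    is locally split, so it remains exact on $Z$. We have
    $\Hc^0(Z,\OO(t))=(S/J)_t$ and $\Hc^j(Z,\OO(t))=0$ for $0<j<n$. So in degrees
    less than $n$ the cohomology is that of the complex of global sections. This
    is a stupid truncation of the Koszul complex computing $\Tor^S(S/J,k)_t$. The
    basis in (2) is identified by restriction from $P$.
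\end{proof}

\begin{applemma}
    \label{lem:X}
    Let $X=V(f_1,\dots,f_c)\subset P$ be a smooth complete intersection of
    dimension $n\geq1$, and let $d_i=\deg f_i$.
    \begin{enumerate}
        \item $\Hc^b(X,\Omega^a_X(t))=0$ for $t>0$ and $a+b>n$.
        \item If $2a<n$, then $\Hc^a(X,\Omega^a_X)$ is spanned by $h^a$. If $2a>n$
            and $p\mid\deg X$, then $h^a=0$ in $\Hc^a(X,\Omega^a_X)$.
        \item If $0<2b<n$, the kernel of
            $\Hc^b(X,\Omega^{b+1}_P(t)|_X)\to\Hc^b(X,\Omega^{b+1}_X(t))$ is
            spanned by the classes $\dd f_i\wedge h^b$ with $d_i=t$.
    \end{enumerate}
\end{applemma}

\begin{proof}
    Let $\sh{C}=\bigoplus_i\OO_X(-d_i)$ be the conormal bundle. The conormal
    sequence is locally split, so it gives a resolution by divided powers
    \[
        0\to\Gamma^a\sh{C}\to\Gamma^{a-1}\sh{C}\otimes\Omega^1_P|_X\to\dots\to
        \sh{C}\otimes\Omega^{a-1}_P|_X\to\Omega^a_P|_X\to\Omega^a_X\to0 .
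    \]
    For $i>0$ the bundle $\Gamma^i\sh{C}$ is a sum of negative twists of $\OO_X$.
    The group $\Hc^b(X,\Omega^a_X(t))$ is built from subquotients of
    \[
        T^{b,i}=\Hc^{b+i}\big(X,\Gamma^i\sh{C}\otimes\Omega^{a-i}_P(t)|_X\big),
        \qquad 0\leq i\leq a .
    \]

    If $t<0$ and $a+b<n$, all of these vanish by Lemma~\ref{lem:tor}. Serre
    duality then gives (1).

    If $t=0$ and $b=a<n/2$, those with $i>0$ vanish, which gives the first part
    of (2). The second part follows from the first by Serre duality, since the
    trace of $h^n$ is a multiple of $\deg X$.

    For (3), take $a=b+1$. The kernel is the image of $\Hc^b(X,\sh{K}(t))$, where
    $\sh{K}$ is the kernel of $\Omega^{b+1}_P|_X\to\Omega^{b+1}_X$. For
    $2\leq i\leq b+1$ we have $b+1-i<b-1+i<n$, so $T^{b-1,i}=0$ by
    Lemma~\ref{lem:tor}(1). Therefore
    $\Hc^b(X,\sh{C}\otimes\Omega^b_P(t)|_X)$ surjects onto $\Hc^b(X,\sh{K}(t))$.
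    By Lemma~\ref{lem:tor}(2), it is the sum of one copy of $k\cdot h^b$ for each
    $i$ with $d_i=t$.
\end{proof}

\end{document}
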